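\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{stmaryrd}
\usepackage{fullpage}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\hL}{\widehat{L}}
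\newcommand{\Gun}{G^{\mathrm{un}}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Iterated chromatic localizations via the moduli of $p$-divisible groups}
\author{Claude}
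\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that coherent sheaves on the moduli stack of one-dimensional $p$-divisible groups have finite cohomology groups, and we prove a purity theorem for its height stratification. As an application, we show that at every prime, every iterated localization of the sphere at Morava $K$-theories of positive height is dualizable and has finitely generated homotopy groups. When the prime exceeds the top height, we identify it as an $E_\infty$-ring with the cochains on a parabolic subgroup of a $p$-adic general linear group.
\end{abstract}

\maketitle

\section{Introduction}

Let $H_n$ be the Honda formal group of height $n$ over $\F_{p^n}$, and let $E_n$ be its Morava $E$-theory, with coefficient ring
\[A = \pi_0 E_n \cong W(\F_{p^n})\llbracket u_1, \ldots, u_{n-1}\rrbracket.\]
The $K(n)$-local sphere is recovered from $E_n$ by descent, and the local spheres of different heights are glued together by chromatic fracture cubes. The vertices of these cubes are the iterated localizations
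\[L_{K(h_r)} \cdots L_{K(h_1)} L_{K(n)} \Sph, \qquad n > h_1 > \cdots > h_r.\]
Mazel-Gee, Peterson, and Stapleton~\cite{MPS} found the moduli problem represented by the coefficient rings of $L_{K(h_r)} \cdots L_{K(h_1)} E_n$, and they closed their paper by pointing toward $p$-divisible groups and chromatic fracture. To get from their rings to the sphere, one must compute the cohomology of the Morava stabilizer group acting on them. That cohomology is our subject.

For thirty years the guide here has been Hopkins's chromatic splitting conjecture~\cite{Hovey}, which predicts in particular that $L_{K(t)} L_{K(n)} \Sph$ is a sum of $2^{n-t}$ local spheres. Here is where matters stand:
\begin{itemize}
\item At height $2$ the conjecture holds for odd $p$, by work of Shimomura--Yabe~\cite{SY} and Goerss--Henn--Mahowald~\cite{GHM}. At $p = 2$, Beaudry, Goerss, and Henn~\cite{BGH} computed the answer, which contains extra Moore spectra.
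\item Barthel, Schlank, Stapleton, and Weinstein~\cite{BSSW} computed the rationalization of $L_{K(n)} \Sph$ for all $n$ and $p$, by passing from the Lubin--Tate tower to Drinfeld space.
\item Barthel, Mann, Ray, Schlank, Senger, Weinstein, and Zhou~\cite{BMRSSWZ} treated $t = n-1$. They computed the cohomology of a completed version of the coefficients, and split the two expected spheres off $L_{K(n-1)} L_{K(n)} \Sph$ when $p - 1 \nmid n - 1$.
\item Preprints of OpenAI prove that the groups $\pi_i L_{K(n)} \Sph$ are finitely generated~\cite{OAfinite}, and that for $p > n+1$ the spectrum $L_{n-1} L_{K(n)} \Sph$ has a filtration with the predicted cofibers~\cite{OAfiltered}. Further preprints disprove the strong form of the conjecture~\cite{OArational} and its weak form~\cite{OAweak}, and show that at $p = n = 3$ this spectrum cannot be finitely built from local spheres at all~\cite{OAassembly}.
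\end{itemize}
So the conjecture needs a replacement. At a general prime it was not known, to our knowledge, even whether $K(t)_* L_{K(n)} \Sph$ has finite rank. Our goal is a structure theorem which holds at all primes and for all chains of positive heights.

\begin{maintheorem}[{Proven below as Theorems~\ref{thm:finite}, \ref{thm:formula}, and~\ref{thm:large}}]
Fix any prime $p$ and heights $n = h_0 > h_1 > \cdots > h_r = t \ge 1$, and set $X = L_{K(h_r)} \cdots L_{K(h_0)} \Sph$.
\begin{enumerate}[label=(\alph*)]
\item The spectrum $X$ is dualizable in the $K(t)$-local category, and every $\pi_i X$ is a finitely generated $\Z_p$-module.
\item The complex which computes the $E_2$-page of the descent spectral sequence for $K(t)_* L_{K(n)} \Sph$ has a filtration with $2^{n-t}$ graded pieces. Each piece is an explicit shift of the cohomology of a group scheme $Q \ltimes (T_p H_t)^{n-t}$ with coefficients in an explicit character, where $Q \subset \GL_{n-t}(\Z_p)$ is parabolic.
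\item Suppose $p > n$, and let $Q \subset \GL_{n-t}(\Z_p)$ be the stabilizer of a flag of summands of ranks $h_i - t$. Then $X$ is equivalent as an $E_\infty$-ring to the continuous cochains on $Q$:
\[L_{K(h_r)} \cdots L_{K(h_0)} \Sph \simeq (L_{K(t)} \Sph)^{BQ}.\]
The fracture map which inserts an intermediate height corresponds to restriction to a smaller parabolic.
\end{enumerate}
\end{maintheorem}

The case $r = 0$ of (a) is the theorem of~\cite{OAfinite}, of which we obtain a different proof. For $p > n+1$, the additive shape of $L_{K(t)} L_{K(n)} \Sph$ can be read off from~\cite{OAfiltered}, and we claim no priority for it. None of the results in the list above is used in our proofs.

The main idea is to stop working only in a formal neighborhood of $H_n$. The quotient of Lubin--Tate space by the stabilizer group is the completion, at its closed point, of the stack of \emph{all} $p$-divisible groups of height $n$ and dimension one. By a theorem of Scholze and Weinstein, the generic fiber of this larger stack is $[\PP^{n-1} / \GL_n(\Z_p)]$, and projective space is smooth and proper. We transport these two properties to the special fiber. Properness becomes the finiteness of coherent cohomology (Theorem~\ref{thm:proper}). Poincar\'e duality becomes a purity theorem (Theorem~\ref{thm:purity}), which says that completing along one more height stratum changes the structure sheaf by a single line bundle in a single degree. The Main Theorem is deduced from these two facts. The strategy of reaching stabilizer group cohomology through $\OO^+$-cohomology of a generic fiber is due to~\cite{BSSW}, where it is carried out up to bounded torsion. Working with all coherent sheaves on the whole stack is what lets us control the torsion.

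\subsection{Conventions}

Complexes are graded cohomologically, and their tensor products, pullbacks, pushforwards, and limits are derived. Each of our stacks over $\F_p$ has affine diagonal and a faithfully flat cover by an affine scheme, and its derived category is defined by descent along that cover. Pushforward of bounded below complexes is computed by a \v{C}ech complex. It therefore commutes with uniformly bounded below filtered colimits, with tensoring by a complex of finite Tor-dimension, and with Tor-independent base change along maps of finite Tor-dimension. It also commutes with limits, and limits preserve complexes in degrees $\ge 0$. We use these facts without comment.

\section{Properness after Scholze--Weinstein}

The goal of this section is to compare the stack of $p$-divisible groups in characteristic $p$ with its generic fiber. We want two things from the comparison:
\begin{enumerate}
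\item The cohomology of a sheaf pulled back to the generic fiber should be the cohomology of the original sheaf, tensored with an explicit complex.
\item Finiteness statements should survive the removal of that complex.
\end{enumerate}

\subsection{The stack and its atlas}

Let $\cM$ be the stack of one-dimensional formal groups over $\F_p$-schemes, with its line bundle $\omega$ of invariant differentials. Let $I_t = (v_1, \ldots, v_{t-1})$ be the ideal of the locus of height at least $t$, so that $I_1 = 0$. Modulo $I_t$, the element $v_t$ is a section of $\omega^{p^t - 1}$.

\begin{definition}
Let $\cX_n$ be the stack of $p$-divisible groups of height $n$ and dimension one over $\F_p$-schemes, and let $\pi_n\colon \cX_n \to \cM$ take the formal group. We write $\cZ_t \subset \cX_n$ for the closed substack cut out by $I_t$, and $\cU_t = \cZ_t \setminus \cZ_{t+1}$ for the \textit{stratum of height $t$}.
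\end{definition}

Over a base on which $I_t$ is nilpotent and $v_t$ is invertible, the formal part of such a group $G$ is a $p$-divisible subgroup of height $t$, with \'etale quotient $G^{\mathrm{et}}$~\cite[II.4.9]{Messing}. This extension splits fpqc-locally, by lifting a basis of $T_p G^{\mathrm{et}}$. Together with Lazard's classification of formal groups, this shows that $\cU_t$ is an fpqc gerbe over $\F_p$.

Let $\Gun$ be the universal deformation of $H_n$, regarded as a $p$-divisible group over $\Spec A$. For $q \ge 0$, let $A^q$ be the algebra over the uncompleted tensor power $A \otimes_{\Z_p} \cdots \otimes_{\Z_p} A$ which classifies chains of isomorphisms between the $q+1$ pullbacks of $\Gun$. These form a cosimplicial ring. We write $\bar A = A/p$ and $\bar A^q = A^q/p$. Recall that a map of $\F_p$-algebras is \textit{relatively perfect} if its relative Frobenius is an isomorphism.

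\begin{lemma}\label{lem:atlas}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $G$ be a $p$-divisible group of height $n$ over a $\Z_p$-algebra $R$. The affine $(R \otimes_{\Z_p} A)$-scheme $\Isom(G, \Gun)$ is flat over $R$, and its image contains every point of characteristic $p$ at which $G$ has dimension one. In particular $A^q$ is $p$-torsion-free, and $\Spec \bar A \to \cX_n$ is a faithfully flat cover with \v{C}ech nerve $\Spec \bar A^\bullet$.
\item The Frobenius $F$ of $\cX_n$ is finite locally free, and each of the $q+1$ maps $\bar A \to \bar A^q$ is relatively perfect.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Truncated Barsotti--Tate groups of height $n$ and level $k$ form an algebraic stack of finite type over $\Z_p$, and $\Gun[p^k]$ is a versal deformation of its special fiber~\cite[Th\'eor\`eme 4.4]{Illusie}. A versal map from a complete local ring to such a stack is flat. Hence $\Isom(G[p^k], \Gun[p^k])$ is flat over $R$, and we pass to the limit over $k$. Over an algebraically closed field of characteristic $p$, a group of height $n$ and dimension one is determined by the height of its formal part, and every height from $1$ to $n$ occurs on $\Spec \bar A$. This gives the claim about the image.

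(b) Let $Z$ be the pullback of $F$ to $\Spec \bar A$. It classifies groups $G'$ with an isomorphism $G'^{(p)} \cong \Gun$. Such a pair is determined by the kernel $D \subset \Gun[p]$ of the Verschiebung $\Gun \to G'$. A finite locally free subgroup $D$ of order $p^{n-1}$ arises in this way exactly when $\Gun[p]/D$ is the Frobenius kernel of $\Gun/D$. So $Z$ is closed in a Grassmannian over $\bar A$. Each of its geometric fibers has one point, so $Z$ is the spectrum of a finite local $\bar A$-algebra with residue field $\F_{p^n}$.

The group $\Gun$ and the Frobenius of $\bar A$ define a map $\Spec \bar A \to Z$. An Artinian point of $Z$ consists of a deformation $G'$ of $H_n$ together with classifying data for $G'^{(p)}$, and the latter exist uniquely by the Lubin--Tate theorem~\cite{LubinTate}. Hence our map is bijective on Artinian points, and is an isomorphism. Thus $F$ pulls back to the Frobenius of $\bar A$, which is finite free. This also says that $\Spec \bar A \to \cX_n$ is relatively perfect, a property stable under base change and composition.
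\end{proof}

A quasicoherent sheaf on $\cX_n$ is a comodule over the flat Hopf algebroid $(\bar A, \bar A^1)$. We call it \textit{coherent} if it is finitely generated over $\bar A$. Since $\bar A$ is Noetherian, every quasicoherent sheaf is the union of its coherent subsheaves. Since $\bar A$ is regular, coherent sheaves are dualizable in the derived category, and all quasicoherent sheaves have Tor-dimension less than $n$. The same remarks apply to each $\cZ_t$. The map $\pi_n$ is flat, by the Landweber exactness of $A$.

\begin{lemma}\label{lem:delta}
There is a rank one \'etale $\F_p$-local system $\delta$ on $\cX_n$ with the following property. For every group $G$ of height $n$ and dimension one over a $p$-complete, $p$-torsion-free ring $R$, the unique lift of $\delta(G)$ to $\Spec R$ restricts over $R[1/p]$ to $(\det T_p G)(-1)/p$, naturally in $G$.
\end{lemma}
\begin{proof}
By Raynaud's theorem on the determinant of the Tate module~\cite[Th\'eor\`eme 4.2.1]{Raynaud}, the local system $(\det T_p \Gun)(-1)/p$ extends from $A[1/p]$ to $A$. Its descent datum extends uniquely from $A^1[1/p]$ to $A^1$. Indeed, a finite \'etale $A^1$-algebra $B$ is $p$-torsion-free with $B/p$ reduced, by Lemma~\ref{lem:atlas}, and so $B$ contains all idempotents of $B[1/p]$. Now descend along the faithfully flat maps of Lemma~\ref{lem:atlas}(a).
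\end{proof}

In particular, if $G'$ is defined over such a ring and $M$ is a finite free $\Z_p$-module, then $\GL(M)$ acts on $\delta(G' \times M \otimes \Q_p/\Z_p)$ through the determinant.

\subsection{The generic fiber}

Put $C = \mathbb{C}_p$ and $\oo = \OO_C/p$. We fix compatible $p$-power roots of unity, which trivialize Tate twists and define $\zeta^a \in \OO_C$ for $a \in \Z[1/p]/\Z$. The word ``almost'' refers to the maximal ideal of $\OO_C$, and $\approx$ denotes an almost isomorphism. An $\OO_C$-module $M$ is \textit{almost finitely generated} if for each rational $\epsilon > 0$ some finitely generated submodule contains $p^\epsilon M$. Such modules are closed under subquotients and extensions~\cite[\S2]{ScholzeHodge}.

For a small v-stack $Y$ over $C$, let $D^a(Y)$ be Mann's category of almost $\OO^+_Y/p$-modules, which satisfies v-descent~\cite[Theorem 1.2.1]{Mann}. We only use objects which are discrete and bounded below, and we need the following basic facts about them~\cite[\S\S3.3--3.4]{Mann}. They are complexes of overconvergent \'etale sheaves, so isomorphisms are detected at geometric points of rank one. Pushforward along a qcqs map preserves them, and it commutes with base change and with uniformly bounded below filtered colimits. Over the classifying stack $B\sH = [\Spa C / \sH]$ of a profinite group, they are complexes of smooth representations on almost $\oo$-modules. The one deep input is Poincar\'e duality.

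\begin{theorem}[Mann]\label{thm:mann}
Let $\sH$ be a compact $p$-adic Lie group acting continuously on $\Z_p^{g+1}$, and let $f\colon [\PP^g_C/\sH] \to B\sH$ be the projection. Let $\cE$ be an object on the source which is v-locally a perfect complex. Then $f_* \cE$ is dualizable, with dual $f_*(\cE^\vee)[2g]$, and every $H^i([\PP^g_C/\sH], \cE)$ is almost finitely generated.
\end{theorem}
\begin{proof}
The group acts trivially on the top cohomology of $\PP^g_C$, so the cup product pairing is equivariant. The first claim may therefore be checked for trivial $\sH$. In that case \cite[Theorems 1.2.4--1.2.6 and 1.2.8]{Mann} say that $f_*$ satisfies the projection formula and has right adjoint $f^*[2g]$. Hence $\underline{\Hom}(f_* \cE, -) \simeq f_*(\cE^\vee)[2g] \otimes -$, as required.

On a dualizable complex of almost $\oo$-modules, each $p^\epsilon$ factors through a perfect complex~\cite[\S3.7]{Mann}. So the cohomology modules $M$ of $f_* \cE$ are almost finitely generated. The ring $\F_p\llbracket \sH \rrbracket$ is Noetherian~\cite{Lazard}, so $H^i(\sH, M)$ is a subquotient of a finite sum of copies of $M$. The Hochschild--Serre spectral sequence finishes the proof.
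\end{proof}

Set $\sG = \GL_n(\Z_p)$ and $\cY = [\PP^{n-1}_C / \sG]$. Let $X_q$ be the v-sheaf over $C$ given by
\[X_q(R, R^+) = \Hom_{\Z_p\text{-alg}}(A^q, R^\circ).\]
It is the spatial diamond attached to the Banach algebra $(A^q \otimes \OO_C)^\wedge_p[1/p]$ with its smallest ring of integral elements. We stress that only the $p$-adic topology is used, so $X_0$ is larger than the Lubin--Tate disc and contains points of every formal height. The Tate module and the Hodge--Tate line $\Lie G \otimes R \subset T_p G \otimes R$ give an augmentation $X_\bullet \to \cY$.

\begin{proposition}\label{prop:nerve}
The map $X_0 \to \cY$ is a v-cover, with \v{C}ech nerve $X_\bullet$.
\end{proposition}
\begin{proof}
Let $C'$ be a complete algebraically closed extension of $C$. By~\cite[Theorem B]{SW}, the functor $G \mapsto (T_p G, \Lie G \otimes C')$ is an equivalence from $p$-divisible groups over $\OO_{C'}$ to pairs consisting of a finite free $\Z_p$-module $T$ and a subspace of $T \otimes C'$. By full faithfulness, the map $X_q \to X_0 \times_\cY \cdots \times_\cY X_0$ is bijective on all $(C', C'^+)$-points. It is qcqs, and hence an isomorphism~\cite[Lemma 12.5]{ECD}.

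By essential surjectivity, a geometric point of $\cY$ comes from a group $G$ over $\OO_{C'}$. The coordinate ring $B$ of $\Isom(G, \Gun)$ is faithfully flat over $\OO_{C'}$, so the Banach algebra $B^\wedge_p[1/p]$ is nonzero and has a point. Thus our geometric point lifts to $X_0$ after a field extension. Since $X_0 \to \cY$ is quasicompact, it is a v-cover~\cite[Lemma 12.11]{ECD}.
\end{proof}

The sheaves $\OO^+/p$ and $\OO^\circ/p$ are almost isomorphic, and on $X_q$ the latter is an $\bar A^q$-algebra. By descent, extension of scalars defines a symmetric monoidal, colimit-preserving functor
\[\nu^*\colon D(\cX_n) \to D^a(\cY).\]
Its cohomology is described by the following sum of Koszul complexes, which lies in degrees $0, \ldots, n-1$:
\[N = \bigoplus_{a \in (\Z[1/p] \cap [0,1))^{n-1}} \Kos(\oo; \zeta^{a_1} - 1, \ldots, \zeta^{a_{n-1}} - 1).\]

\begin{proposition}\label{prop:nearby}
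There is a complex $\cN$ of $(\OO \otimes_{\F_p} \oo)$-modules on $\cX_n$, whose value on $\bar A$ is almost isomorphic to $\bar A \otimes_{\F_p} N$, such that
\[R\Gamma(\cX_n, \cF \otimes \cN) \approx R\Gamma(\cY, \nu^* \cF)\]
naturally in the quasicoherent sheaf $\cF$. It receives an almost map $\OO \otimes \oo \to \cN$, the \emph{unit}, which over $\bar A$ is the inclusion of the direct summand of degree zero with $a = 0$.
\end{proposition}
\begin{proof}
This is Faltings's computation with toric charts, as in~\cite[\S5]{ScholzeHodge}. Choose one of the maps $A \to A^q$, and let $z_i \in A^q$ be the image of the unit $1 + u_i$. By Lemma~\ref{lem:atlas}, the ring $A^q[z_1^{1/p^\infty}, \ldots, z_{n-1}^{1/p^\infty}]$ is $p$-torsion-free with perfect reduction. Its completed tensor product with $\OO_C$ is therefore perfectoid, and it defines an affinoid perfectoid $\Z_p^{n-1}$-torsor over $X_q$. The cohomology of $\OO^+/p$ on this torsor is almost concentrated in degree zero, where it is $\bigoplus_a (\bar A^q \otimes \oo) z^a$. The $i$th generator of $\Z_p^{n-1}$ multiplies $z^a$ by $\zeta^{a_i}$. Hence
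\[R\Gamma(X_q, \OO^\circ/p) \approx \bar A^q \otimes_{\F_p} N.\]
This holds for each choice of $A \to A^q$, compatibly with the case $q = 0$. So these complexes form an almost Cartesian cosimplicial $\bar A^\bullet$-module. Tensoring with the maximal ideal of $\OO_C$ makes it Cartesian, and this defines $\cN$. For coherent $\cF$, dualizability gives $R\Gamma(X_q, \nu^* \cF) \approx (\cF \otimes \cN)(\bar A^q)$, and we totalize using Proposition~\ref{prop:nerve}. The general case follows by filtered colimits.
\end{proof}

\subsection{Finiteness}

Let $\cN'$ be the cone of the unit. Up to almost isomorphism, both $\cN$ and $\cN'$ lie in degrees $0, \ldots, n-1$ and have flat cohomology sheaves. Fix $t$. We call a sheaf of $(\OO \otimes \oo)$-modules on $\cZ_t$ \textit{standard} if it has the form $\cG \otimes_{\oo_L} \oo$, where $L \subset C$ is finite over $\Q_p$, $\oo_L = \OO_L/p$, and $\cG$ is a coherent sheaf with an action of $\oo_L$. The ring $\oo$ is the union of the finite local rings $\oo_L$, and it is flat, hence free, over each. So a standard sheaf is a direct sum of copies of a coherent one.

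The next lemma is a very explicit case of the almost coherence of nearby cycles studied by Zavyalov~\cite{Zavyalov}.

\begin{lemma}\label{lem:approx}
Let $\cF$ be coherent on $\cZ_t$, and let $\cH$ be a cohomology sheaf of $\cF \otimes \cN$ or of $\cF \otimes \cN'$. For each $\epsilon > 0$ there is a map from a standard sheaf to $\cH$ whose kernel and cokernel are killed by $p^\epsilon$.
\end{lemma}
\begin{proof}
Each $H^j(N)$ is a direct sum of finitely presented $\oo$-modules, all but finitely many of which are killed by $p^{\epsilon/2}$. Hence multiplication by $p^\epsilon$ on $\cH(\bar A)$ factors as
\[\cH(\bar A) \xrightarrow{\alpha} M \xrightarrow{\beta} \cH(\bar A),\]
with $M$ finitely presented over $\bar A \otimes \oo$. This ring is coherent, being a filtered colimit of Noetherian rings along flat maps.

Choose a coherent subsheaf $\cG_0 \subset \cH$ containing the images of a finite set of generators of $M$. Then the cokernel of $\varphi\colon \cG_0 \otimes \oo \to \cH$ is killed by $p^\epsilon$. Over $\bar A$, the module $\ker(\alpha\varphi)$ is finitely generated, and
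\[p^\epsilon \ker(\alpha \varphi) \subset \ker \varphi \subset \ker(\alpha \varphi).\]
Choose a coherent subsheaf $\cG_1 \subset \ker \varphi$ containing generators of the left-hand module. It lies in $\cG_0 \otimes \oo_L$ for some $L$, and we take $\cG = (\cG_0 \otimes \oo_L)/\oo_L \cG_1$.
\end{proof}

We can now remove $\cN$. We will need to do so twice, so we argue axiomatically.

\begin{proposition}\label{prop:bootstrap}
Let $h^*$ be an $\F_p$-linear cohomological functor on $D^b(\cZ_t)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For $i < 0$, the functor $h^i$ vanishes on sheaves.
\item If $\cG$ is coherent and $h^i(\cG)$ is finite, then $h^i$ commutes with direct sums of copies of $\cG$.
\item For all $i$ and all coherent $\cF$, the module $h^i(\cF \otimes \cN)$ is almost finitely generated.
\end{enumerate}
Then $h^i(\cF)$ is finite for all $i$ and all coherent $\cF$.
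\end{proposition}
\begin{proof}
We induct on $i$, starting from (i). Suppose that $h^j$ is finite on all coherent sheaves for $j < i$. By (ii), for such $j$ the module $h^j(\cG \otimes_{\oo_L} \oo) = h^j(\cG) \otimes_{\oo_L} \oo$ is finitely generated. By Lemma~\ref{lem:approx}, $h^j(\cH)$ is then almost finitely generated for each cohomology sheaf $\cH$ of $\cF \otimes \cN'$. That complex almost lies in degrees $\ge 0$, so $h^{i-1}(\cF \otimes \cN')$ is almost finitely generated. The almost exact sequence
\[h^{i-1}(\cF \otimes \cN') \to h^i(\cF \otimes \oo) \to h^i(\cF \otimes \cN)\]
and (iii) show that the middle term is almost finitely generated. It contains the free module $h^i(\cF) \otimes \oo$, because each finite-dimensional $\F_p$-subspace of $\oo$ is a retract. An almost finitely generated free $\oo$-module has finite rank.
\end{proof}

\begin{theorem}[Properness]\label{thm:proper}
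For every coherent sheaf $\cF$ on $\cX_n$ and every $i$, the group $H^i(\cX_n, \cF)$ is finite.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:bootstrap} to $H^*(\cX_n, -)$, noting that $\cX_n = \cZ_1$. Conditions (i) and (ii) are clear. Condition (iii) follows from Proposition~\ref{prop:nearby} and Theorem~\ref{thm:mann}.
\end{proof}

\section{A purity theorem}

Throughout this section we fix $1 \le t < n$, and we set $m = n - t$ and $e = m(t+2)$.

\begin{definition}
On $\cM$, or on any stack flat over it, let $\OO_{t,k} = v_t^{-1} \OO/I_t^k$ be the pushforward of the structure sheaf of the $k$th thickening of the height $t$ stratum. Define
\[\Lambda_t \cF = \lim_k \cF \otimes \OO/I_t^k, \qquad \hL_t \cF = \lim_k \cF \otimes \OO_{t,k}.\]
On $\cU_t \subset \cX_n$, and hence on its thickenings, define the rank one $\F_p$-local system
\[\chi_{n,t} = \delta^{m} \otimes \det(T_p G^{\mathrm{et}}/p)^{-n}.\]
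\end{definition}

The functor $\hL_t$ is the algebraic counterpart of $K(t)$-localization; compare~\cite{BHV}. These limits are formed on the stack and do not commute with restriction to the atlas. This is why the following statement is possible.

\begin{theorem}[Purity]\label{thm:purity}
There is a fiber sequence in $D(\cX_n)$
\[\lim_k \, (\chi_{n,t} \otimes \OO_{t,k})[-e] \longrightarrow \Lambda_t \OO \longrightarrow \Lambda_{t+1} \OO.\]
\end{theorem}
\begin{proof}
Write $\cZ = \cZ_t$ and $\chi = \chi_{n,t}$. For a complex $\cF$ on $\cZ$, put $\cF_k = \cF \otimes \omega^{-k(p^t-1)}$ and
\[\Theta(\cF) = \lim \left( \cdots \xrightarrow{v_t} \cF_2 \xrightarrow{v_t} \cF_1 \xrightarrow{v_t} \cF_0 \right).\]
This is the fiber of the map from $\cF$ to its $v_t$-adic completion. We need the following result, proven below as Proposition~\ref{prop:gysin}: naturally in the coherent sheaf $\cF$ on $\cZ$,
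\begin{equation}\label{eq:gysin}
H^i(\cZ, \Theta(\cF \otimes \cN)) \approx H^{i-e}(\cU_t, \chi \otimes \cF \otimes \cN),
\end{equation}
and these modules are almost finitely generated. Granting this, we argue in three steps.

\emph{Step 1: pulling $\cN$ out of the limit.} We apply Proposition~\ref{prop:bootstrap} to $h^* = H^*(\cZ, \Theta(-))$. Condition (i) is clear and (iii) has just been granted. For (ii), let $\cG$ be coherent and let $W$ be an $\F_p$-vector space. The towers $\{H^j(\cZ, \cG_k)\}_k$ consist of finite groups by Theorem~\ref{thm:proper}. They are therefore Mittag-Leffler, also after tensoring with $W$, and so
\[h^i(\cG \otimes W) = \lim_k \left( H^i(\cZ, \cG_k) \otimes W \right).\]
If $h^i(\cG)$ is finite, then the tower in degree $i$ is pro-isomorphic to its limit, which gives (ii).

It follows that every $h^i(\cG)$ is finite, and that $h^*$ commutes with sums of copies of $\cG$. Now consider the natural map
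\[H^*(\cZ, \Theta(\OO_\cZ) \otimes \cH) \to H^*(\cZ, \Theta(\cH)),\]
where the tensor product is over $\OO_\cZ$. It is an isomorphism for coherent $\cH$ by dualizability, and hence for standard $\cH$. By Lemma~\ref{lem:approx} it is an almost isomorphism for the cohomology sheaves of $\cF \otimes \cN$, and hence for $\cF \otimes \cN$ itself. Thus \eqref{eq:gysin} becomes
\begin{equation}\label{eq:gysin2}
H^i(\cZ, \Theta(\OO_\cZ) \otimes \cF \otimes \cN) \approx H^{i-e}(\cU_t, \chi \otimes \cF \otimes \cN).
\end{equation}

\emph{Step 2: passing to a fiber.} Both sides of \eqref{eq:gysin2} commute with filtered colimits in $\cF$, so it holds naturally for all quasicoherent sheaves on $\cZ$. Choose a geometric point $y\colon \Spec \Omega \to \Spec \bar A$ of formal height $t$, regard it as an affine morphism to $\cZ$, and take $\cF = y_* \Omega$. With $V = y^* \Theta(\OO_\cZ)$, the projection formula gives
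\[\bigoplus_{j} H^j(V) \otimes_\Omega H^{i-j}(y^* \cN) \approx \chi_y \otimes H^{i-e}(y^* \cN).\]
By naturality this is $(\Omega \otimes \oo)$-linear and equivariant for $\Aut(G_y)$.

We have $y^* \cN \approx \Omega \otimes_{\F_p} N$. This complex lies in degrees $0, \ldots, n-1$, and its cohomology is not almost zero at either end. If $H^j(V) \ne 0$, then taking $i = j$ gives $j \ge e$, and taking $i = j + n - 1$ gives $j \le e$. So $V$ is concentrated in degree $e$, and
\[H^e(V) \otimes_\Omega H^0(y^* \cN) \approx \chi_y \otimes H^0(y^* \cN).\]
Multiply both sides by $p^{2/3}$. The element $\zeta^a - 1$ divides $p^{2/3}$ unless $\zeta^a = \pm 1$, in which case it vanishes in $\oo$. Hence $p^{2/3} H^0(y^* \cN)$ is almost isomorphic to a free module of finite nonzero rank over $\Omega \otimes \OO_C/p^{1/3}$. Comparing ranks shows that $H^e(V)$ is a line. When $p$ is odd, only $a = 0$ contributes, so this free module lies in the image of the unit and $\Aut(G_y)$ acts trivially on it. In that case $\Aut(G_y)$ acts on $H^e(V)$ by $\chi_y$.

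The point $y$ is a faithfully flat cover of $\cU_t$, and $v_t$ acts invertibly on $\Theta(\OO_\cZ)$. We conclude that $\Theta(\OO_\cZ)[e]$ is the pushforward of a line bundle on $\cU_t$.

\emph{Step 3: thickening.} Let $\cK$ be the fiber of $\Lambda_t \OO \to \Lambda_{t+1} \OO$. The sheaves $\OO/I_t^k$ are dualizable, so tensoring with them commutes with limits. The Artin--Rees lemma then gives
\[\cK \otimes \OO/I_t \simeq \Theta(\OO_\cZ), \qquad \cK \simeq \lim_k \cK \otimes \OO/I_t^k.\]
Filtering by powers of $I_t$ and using Step 2, we see that $(\cK \otimes \OO/I_t^k)[e]$ is pushed forward from the $k$th thickening of $\cU_t$. There it is a line bundle $\cL_k$, since its reduction modulo a nilpotent ideal is one.

Since $F$ is finite locally free, $F^*$ commutes with limits. It also carries the powers of $I_t$, and those of $I_{t+1}$, to a cofinal system of ideals. Therefore $F^* \cK \simeq \cK$. This gives compatible trivializations of the bundles $\cL_k^{p-1}$, that is, a $\mu_{p-1}$-torsor. So $\cL_k = \chi' \otimes \OO$ compatibly in $k$, for a single rank one $\F_p$-local system $\chi'$ on $\cU_t$. If $p = 2$, then $\chi$ and $\chi'$ are both trivial. If $p$ is odd, Step 2 shows that $\Aut(G_y)$ acts trivially on $\chi' \otimes \chi^{-1}$. As $\cU_t$ is a gerbe, this local system comes from $\Spec \F_p$, and so its associated line bundle is trivial. In both cases $\cL_k \cong \chi \otimes \OO$, compatibly in $k$.
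\end{proof}

\begin{proposition}\label{prop:gysin}
There is a natural almost isomorphism \eqref{eq:gysin}, and its two sides are almost finitely generated.
\end{proposition}
\begin{proof}
Let $T' \subset \Z_p^n$ be a summand of rank $t$, with quotient $T''$ and stabilizer $\sP \subset \sG$. Put $\cY' = [\PP(T' \otimes C)/\sP]$, where $\PP$ denotes the space of lines. We have qcqs maps
\[c\colon \cY' \to \cY, \qquad f\colon \cY \to B\sG, \qquad f'\colon \cY' \to B\sP,\]
with $f_* c_* = \Ind_\sP^\sG f'_*$. Let $\chi_\sP$ be the mod $p$ character
\[\chi_\sP = \det(T')^m \det(T'')^{-t} = \det(\Z_p^n)^m \det(T'')^{-n}.\]
We claim that for any bounded complex $\cG$ on $\cZ$, regarded as a complex on $\cX_n$,
\begin{gather}
c^* \nu^* (\cG[v_t^{-1}]) \approx c^* \nu^* \cG, \qquad c^* \nu^* (\chi \otimes \cG[v_t^{-1}]) \approx \chi_\sP \otimes c^* \nu^* \cG, \label{eq:restrict} \\
\nu^* (\cG[v_t^{-1}]) \approx c_* c^* \nu^* (\cG[v_t^{-1}]). \label{eq:support}
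\end{gather}

A point of $\cY'$ is given v-locally by a group $G$ over some $R^\circ$ with constant Tate module, together with a surjection $T_p G \to T''$ which kills the Hodge--Tate line. The induced maps $G[p^k] \to T''/p^k$ over $R$ are described by idempotents in $\OO(G[p^k])[1/p]$. By~\cite[Theorem B]{SW}, these idempotents are integral at every geometric point of rank one. They therefore lie in the finite projective $R^\circ$-module $\OO(G[p^k])$. We obtain a map $G \to T'' \otimes \Q_p/\Z_p$ over $R^\circ$, which is surjective because $R$-points of $G[p^k]$ are integral. Hence $\Spec R^\circ/p \to \cX_n$ avoids $\cZ_{t+1}$, and over the preimage of $\cU_t$ we have $T_p G^{\mathrm{et}} = T''$. Together with Lemma~\ref{lem:delta}, this proves \eqref{eq:restrict}.

We check \eqref{eq:support} at a geometric point, given by a group $G$ over $\OO_{C'}$ whose special fiber has formal height $s$. If $s < t$, then $\Spec \OO_{C'}/p$ misses $\cZ$. If $s > t$, then $v_t$ is nilpotent on it. In both cases the fiber of $\nu^*(\cG[v_t^{-1}])$ vanishes, and by base change so does the fiber of the right-hand side. If $s = t$, then $G$ has exactly one \'etale quotient of height $m$, so the fiber of $c$ is a single point. This proves \eqref{eq:support}.

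Now let $\cF$ be coherent on $\cZ$, and form duals on $\cX_n$. The complex $\cF^\vee$ is pushed forward from $\cZ$, and $\colim_k (\cF_k)^\vee = \cF^\vee[v_t^{-1}]$. We compute:
\begin{align*}
R\Gamma(\cZ, \Theta(\cF \otimes \cN))
& \approx \lim_k R\Gamma(\cY, \nu^* \cF_k) && \text{(Proposition~\ref{prop:nearby})} \\
& \approx \lim_k \RHom_\sG(f_* \nu^* (\cF_k)^\vee, \oo)[2-2n] && \text{(Theorem~\ref{thm:mann})} \\
& \approx \RHom_\sG(f_* \nu^* (\cF^\vee[v_t^{-1}]), \oo)[2-2n] \\
& \approx \RHom_\sG(\Ind_\sP^\sG f'_* c^* \nu^* \cF^\vee, \oo)[2-2n] && \text{(by \eqref{eq:restrict} and \eqref{eq:support})} \\
& \approx \RHom_\sP(f'_* c^* \nu^* \cF^\vee, \chi_\sP \otimes \oo)[2-2n-tm] && \text{(Lemma~\ref{lem:adjoint} below)} \\
& \approx R\Gamma(\cY', \chi_\sP \otimes c^* \nu^* \cF)[2t-2n-tm] && \text{(Theorem~\ref{thm:mann}).}
\end{align*}
The final shift is $-e$, and the final complex has almost finitely generated cohomology by Theorem~\ref{thm:mann}. By \eqref{eq:restrict}, and by \eqref{eq:support} applied to $\chi \otimes \cF[v_t^{-1}]$, it agrees with $R\Gamma(\cY, \nu^*(\chi \otimes \cF[v_t^{-1}]))[-e]$. Proposition~\ref{prop:nearby} identifies this with the right-hand side of \eqref{eq:gysin}.
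\end{proof}

The remaining lemma is a compact form of the duality for parabolic induction studied by Kohlhaase~\cite{Kohlhaase} and Heyer~\cite{Heyer}. We include a proof in order to fix the character.

\begin{lemma}\label{lem:adjoint}
Naturally in the complex $B$ of smooth $\oo[\sP]$-modules,
\[\RHom_\sG(\Ind_\sP^\sG B, \oo) \simeq \RHom_\sP(B, \chi_\sP \otimes \oo)[-tm].\]
\end{lemma}
\begin{proof}
Smooth induction is exact and preserves sums, so it has a right adjoint $\rho$ on derived categories, and $\rho(\oo)$ lies in degrees $\ge 0$. For $j \ge 2$ let $\sG_j = 1 + p^j M_n(\Z_p)$ and $\sP_j = \sP \cap \sG_j$. These groups are uniform. By Lazard~\cite{Lazard}, they are Poincar\'e duality groups whose mod $p$ cohomology is exterior on the dual of the mod $p$ Lie algebra. Hence
\begin{align*}
H^i(\rho(\oo)) = \colim_j H^i(\sP_j, \rho(\oo)) & = \colim_j \Ext^i_{\sG_2}(\Ind_{\sP_j}^{\sG_2} \oo, \oo) \\
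& = \colim_j \Hom\left( H^{n^2-i}(\sP_j, \F_p), H^{n^2}(\sG_2, \oo) \right),
\end{align*}
equivariantly for $\sP$, with transition maps induced by corestriction. Restriction from $\sP_j$ to $\sP_{j+1}$ vanishes in positive degrees. By duality, corestriction is bijective in the top degree $\dim \sP$ and zero in the others. So $\rho(\oo)$ is free of rank one in degree $n^2 - \dim \sP = tm$. The group $\sP$ acts on it by the inverse of the determinant of $\Lie \sG / \Lie \sP = \Hom(T', T'')$, and this is $\chi_\sP$.
\end{proof}

\section{An assembly theorem}

We now push the purity theorem forward to $\cM$ and draw the topological consequences. No further $p$-adic geometry is needed.

\subsection{Flags of $p$-divisible groups}

\begin{definition}
A \textit{chain} is a sequence of integers $\bs = (s_0 > s_1 > \cdots > s_l \ge 1)$ with $l \ge 0$. Let $\cP_\bs$ be the stack of flags $G_0 \supset G_1 \supset \cdots \supset G_l$ of one-dimensional $p$-divisible groups over $\F_p$-schemes, where $G_i$ has height $s_i$ and the quotients are \'etale. It has forgetful maps
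\[b\colon \cP_\bs \to \cX_{s_0}, \qquad a\colon \cP_\bs \to \cX_{s_l}, \qquad \pi_\bs = \pi_{s_0} b = \pi_{s_l} a\colon \cP_\bs \to \cM.\]
We attach to $\bs$ a local system on $\cP_\bs$ and an integer:
\[\chi_\bs = \bigotimes_{i=1}^l \delta(G_{i-1})^{s_{i-1} - s_i} \otimes \det(T_p(G_{i-1}/G_i)/p)^{-s_{i-1}}, \qquad d(\bs) = \sum_{i=1}^l \big( (s_{i-1} - s_i)(s_i + 2) - 1 \big).\]
For $1 \le t \le s_l$, fix a flag of summands $\Z_p^{s_0 - t} = M_0 \supset \cdots \supset M_l$ with $M_i$ of rank $s_i - t$. Let $Q_{\bs,t} \subset \GL_{s_0 - t}(\Z_p)$ be its stabilizer, and put
\[J_{\bs,t} = Q_{\bs,t} \ltimes \Hom(M_0, T_p H_t).\]
Here $T_p H_t = \lim_k H_t[p^k]$, so that $J_{\bs,t}$ is an affine group scheme over $\F_{p^t}$.
\end{definition}

Flags split fpqc-locally. Therefore $a$ exhibits $\cP_\bs$ as the classifying stack over $\cX_{s_l}$ of the flat group scheme $Q_{\bs, s_l} \ltimes \Hom(\Z_p^{s_0 - s_l}, T_p G_l)$. In particular $a$ and $\pi_\bs$ are flat. For the same reason, the fiber of $\pi_\bs$ over the point
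\[x_t\colon \Spec \F_{p^t} \to \cM\]
classifying $H_t$ is $BJ_{\bs,t}$ when $t \le s_l$. It is empty otherwise. The map $x_t$ is a flat map followed by a regular immersion, so it has finite Tor-dimension.

The Koszul description in the next lemma also plays a role in~\cite{OAfinite}.

\begin{lemma}\label{lem:group}
Let $G$ be a connected $p$-divisible group of height $s$ and dimension one over a complete Noetherian local $\F_p$-algebra $R$. Let $M = \Z_p^m$ with $m \ge 1$, let $Q \subset \GL(M)$ be the stabilizer of a flag of summands, and put $J = Q \ltimes \Hom(M, T_p G)$.
\begin{enumerate}[label=(\alph*)]
\item If $V$ is a representation of $J$ which is finitely generated over $R$, then so is each $H^i(J, V)$. Moreover, $H^*(\Hom(M, T_p G), R) \cong \bigwedge^*(M \otimes \Lie G^\vee)$ as representations of $Q$.
\item Suppose $p > s + m$. Then $H^*(Q, \F_p)$ is finite, the map $R\Gamma(Q, \F_p) \otimes R \to R\Gamma(J, R)$ is an equivalence, and $R\Gamma(J, \det(M)^{-s} \otimes R) = 0$.
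\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write $U = \Hom(M, T_p G)$. If $s = 1$, then $U$ is of multiplicative type and has no higher cohomology, and $\Lie G^\vee = 0$. If $s > 1$, then $M \otimes G^\vee$ is connected, so its ring of functions $\Lambda$ is a power series ring over $R$ in $m(s-1)$ variables~\cite[\S2.2]{Tate}. By Cartier duality, representations of $U$ are the $\Lambda$-modules supported on the union of the subschemes $(M \otimes G^\vee)[p^k]$. This subcategory is closed under injective hulls, as $\Lambda$ is Noetherian. Hence $H^*(U, V) = \Ext^*_\Lambda(R, V)$, which is computed by a Koszul complex. It is finitely generated, and for $V = R$ it is the stated exterior algebra. We pass from $U$ to $J$ by the Hochschild--Serre spectral sequence, using that $\F_p \llbracket Q \rrbracket$ is Noetherian.

(b) Take $Q$ to be block upper triangular. Let $Q_1 \subset Q$ consist of the matrices which are upper unitriangular modulo $p$, and let $D = \mu_{p-1}^m$ be the diagonal Teichm\"uller subgroup. The index of $D Q_1$ in $Q$ is prime to $p$, so $H^*(Q, V)$ injects into $H^*(Q_1, V)^D$.

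Since $m < p - 1$, the pro-$p$ Iwahori subgroup of $\GL(M)$ has a $D$-invariant $p$-valuation~\cite[III.3.2.7]{Lazard}, and hence so does $Q_1$. The mod $p$ cohomology of $Q_1$ is then the abutment of a natural spectral sequence which starts from the cohomology of its Lazard Lie algebra~\cite{Sorensen}. That Lie algebra has a basis consisting of $m$ diagonal elements and one root vector for each root of $Q$. Consequently $H^*(Q_1, \F_p)$ is finite, and each of its $D$-weights is represented by a sum $\rho \in \Z^m$ of distinct roots. Such a sum has $\sum \rho_i = 0$ and $|\rho_i| \le m - 1$.

The module $\Lie G^\vee$ is free of rank $s - 1$. So the weights $\lambda$ of $\bigwedge^j(M \otimes \Lie G^\vee)$ satisfy $0 \le \lambda_i \le s-1$ and $\sum \lambda_i = j$. Filter the coefficients so that $Q_1$ acts trivially on the graded pieces. By (a), it now suffices to make two observations.
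\begin{itemize}
\item If $j > 0$, then some coordinate of $\lambda + \rho$ is positive, and that coordinate is at most $s + m - 2$.
\item For any $j$, choose $i$ with $\rho_i \le 0$. Then $-(s + m - 1) \le \lambda_i + \rho_i - s \le -1$.
\end{itemize}
Since $s + m - 1 < p - 1$, in each case the coordinate is nonzero modulo $p - 1$, and so there are no $D$-invariants.
\end{proof}

\subsection{The assembly filtration}

Let $D^+_{\mathrm{coh}}$ denote the bounded below complexes with coherent cohomology sheaves. The map $b$ has finite Tor-dimension, because $\bar A$ is regular. By Lemma~\ref{lem:group}(a), applied over the atlas of $\cX_{s_l}$, the functors
\[\cF \mapsto a_* b^* \cF \qquad \text{and} \qquad \cF \mapsto a_*(\chi_\bs \otimes b^* \cF)\]
carry $D^+_{\mathrm{coh}}(\cX_{s_0})$ into $D^+_{\mathrm{coh}}(\cX_{s_l})$.

For a chain $(n > s)$, the connected--\'etale sequence shows that $b\colon \cP_{(n,s)} \to \cX_n$ is an isomorphism over each thickening of the height $s$ stratum. There it identifies $\chi_{(n,s)}$ with $\chi_{n,s}$. By the projection formula, for $\cF \in D^+_{\mathrm{coh}}(\cX_n)$ we obtain
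\begin{align}
\hL_s \pi_{n*} \cF & \simeq \hL_s \pi_{s*} a_* b^* \cF, \label{eq:lower} \\
\pi_{n*} \lim_k \, (\cF \otimes \chi_{n,s} \otimes \OO_{s,k}) & \simeq \hL_s \pi_{s*} a_* (\chi_{(n,s)} \otimes b^* \cF). \label{eq:lowertwist}
\end{align}

\begin{theorem}[Assembly]\label{thm:assembly}
Let $\cF \in D^+_{\mathrm{coh}}(\cX_n)$. Then $\hL_n \pi_{n*} \cF$ has a finite filtration with one graded piece
\[\pi_{\bs*}(\chi_\bs \otimes b^* \cF)[-d(\bs)]\]
for each chain $\bs$ with $s_0 = n$. The filtration begins with the natural map $\pi_{n*} \cF \to \hL_n \pi_{n*} \cF$, which corresponds to the chain $(n)$.
\end{theorem}
\begin{proof}
On $\cX_n$ we have $\Lambda_1 = \mathrm{id}$ and $\Lambda_n = \hL_n$, and $\hL_n$ commutes with $\pi_{n*}$. So we filter by the pushforward of the tower
\[\cF = \Lambda_1 \cF \to \Lambda_2 \cF \to \cdots \to \Lambda_n \cF.\]
Tensoring with $\cF$ commutes with the limits in Theorem~\ref{thm:purity}. For bounded $\cF$ this holds by dualizability. In general, the truncation $\tau^{>j} \cF$ affects either side only in degrees above $j - n$. Hence the cofiber of $\Lambda_s \cF \to \Lambda_{s+1} \cF$ is
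\[\lim_k \, (\cF \otimes \chi_{n,s} \otimes \OO_{s,k})[1 - (n-s)(s+2)].\]
By \eqref{eq:lowertwist}, its pushforward is $\hL_s \pi_{s*} \cF'$, where
\[\cF' = a_*(\chi_{(n,s)} \otimes b^* \cF)[-d(n,s)] \in D^+_{\mathrm{coh}}(\cX_s).\]
By induction on $n$, this has a filtration indexed by the chains $\bs'$ which begin with $s$. We have $\cP_{(n,s)} \times_{\cX_s} \cP_{\bs'} = \cP_{(n, \bs')}$. Base change for the flat map $a$ therefore identifies the piece indexed by $\bs'$ with the one claimed for the chain $(n, \bs')$.
\end{proof}

Call a complex on $\cM$ \textit{constructible} if it has a finite filtration whose graded pieces have the form $\pi_{n*} \cF$, for varying $n \ge 1$ and $\cF \in D^+_{\mathrm{coh}}(\cX_n)$.

\begin{corollary}\label{cor:constructible}
Let $\cG$ be constructible and let $t \ge 1$. Then $\hL_t \cG$ is constructible, and the groups $H^i(\cM, \cG \otimes \omega^j)$ and $H^i(x_t^* \cG)$ are finite for all $i$ and $j$.
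\end{corollary}
\begin{proof}
We may assume that $\cG = \pi_{n*} \cF$. The groups $H^i(\cM, \cG \otimes \omega^j)$ are finite by Theorem~\ref{thm:proper}. If $t > n$, then $\hL_t \cG$ and $x_t^* \cG$ vanish. If $t \le n$, then \eqref{eq:lower} reduces the first claim to the case $t = n$, which follows from Theorem~\ref{thm:assembly}. By base change, $x_t^* \cG$ is the cohomology of $J_{(n),t}$ with coefficients in a bounded below complex with finite cohomology groups, so Lemma~\ref{lem:group}(a) applies.
\end{proof}

\begin{corollary}\label{cor:gaga}
If $p > n$, then $\pi_{n*} \OO \to \hL_n \pi_{n*} \OO$ is an equivalence.
\end{corollary}
\begin{proof}
By the proof of Theorem~\ref{thm:assembly}, it suffices to show that $a_*(\chi_{(n,s)} \otimes \OO) = 0$ for each $s < n$. We check this over the atlas of $\cX_s$, with $M = \Z_p^{n-s}$. The connected group scheme $\Hom(M, T_p G)$ acts trivially on the \'etale local system $\chi_{(n,s)}$. By Lemma~\ref{lem:delta}, the group $\GL(M)$ acts on it by $\det^{n-s} \cdot \det^{-n} = \det^{-s}$. Now apply Lemma~\ref{lem:group}(b).
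\end{proof}

\subsection{Iterated localizations of the sphere}

Fix a chain $\bh = (n = h_0 > \cdots > h_r = t)$, and write
\[\Phi = L_{K(h_r)} \cdots L_{K(h_1)}, \qquad X = \Phi L_{K(n)} \Sph.\]
Let $K_t = E_t/(p, u_1, \ldots, u_{t-1})$, which is a finite sum of shifts of $K(t)$.

Let $E^q = L_{K(n)} E_n^{\otimes (q+1)}$ be the $K(n)$-local Amitsur complex. The ring $\pi_0 E^q$ consists of the continuous $A$-valued functions on the $q$th power of the Morava stabilizer group~\cite{DH}, and it is flat over $A$. By the theorem of Hopkins and Ravenel, in the form of~\cite[Theorem 4.18 and Proposition 10.10]{Mathew}, there is a $k$ such that any $k$ consecutive maps in the tower of fibers of $L_{K(n)} \Sph \to \Tot_j E^\bullet$ have null composite. Every exact functor preserves this property. So for any spectrum $W$, the \textit{descent spectral sequence}
\begin{equation}\label{eq:descent}
H^i(\pi_j(W \otimes \Phi E^\bullet)) \Longrightarrow \pi_{j-i}(W \otimes X)
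\end{equation}
converges, with a horizontal vanishing line on a finite page.

Suppose that $R$ is a commutative $E_n$-algebra with even homotopy and with $\pi_0 R$ flat over $A$. Let $\cS(R)$ be the pushforward of $\OO$ along the flat affine map $\Spec(\pi_0 R/p) \to \cM$. By Landweber exactness,
\begin{equation}\label{eq:dictionary}
\pi_{2j}(R/p) = R\Gamma(\cM, \cS(R) \otimes \omega^j), \qquad (K_t)_0 R = x_t^* \cS(R),
\end{equation}
and the odd groups vanish. For $1 \le s \le n$, the standard formula for $K(s)$-localization~\cite[Lemma 2.3]{Hovey}, \cite[Proposition 7.10]{HS} shows that $L_{K(s)} R$ is even, with
\[\pi_0 L_{K(s)} R = (\pi_0 R)[u_s^{-1}]^\wedge_{(p, u_1, \ldots, u_{s-1})}.\]
This ring is again flat over $A$, as $A$ is Noetherian. Reducing modulo $p$, we see that the natural maps
\begin{equation}\label{eq:localize}
\cS(L_{K(s)} R) \longrightarrow \hL_s \cS(L_{K(s)} R) \longleftarrow \hL_s \cS(R)
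\end{equation}
are equivalences. The ring $\pi_0 \Phi E^0$ obtained by iterating this formula is the one studied in~\cite{MPS}.

\begin{proposition}\label{prop:E2}
There is an equivalence $\Tot \cS(\Phi E^\bullet) \simeq \hL_{h_r} \cdots \hL_{h_0} \pi_{n*} \OO$.
\end{proposition}
\begin{proof}
The sheaves $\OO_{s,k}$ have finite Tor-dimension, so $\hL_s$ commutes with totalizations of cosimplicial sheaves. By \eqref{eq:localize}, we may therefore assume that $r = 0$. The $p$-divisible groups over the rings $\pi_0 E^q$ define an augmentation $\Spec(\pi_0 E^\bullet/p) \to \cX_n$, and hence maps
\[\OO \to \pi_{n*} \OO \to \Tot \cS(E^\bullet).\]
Over the height $n$ stratum of $\cM$, the map $\pi_n$ is an isomorphism, and $\Spec(\pi_0 E^\bullet/p)$ is the \v{C}ech nerve of the cover $x_n$. So both maps become equivalences after tensoring with $\OO_{n,1}$, hence with every $\OO_{n,k}$, and hence after applying $\hL_n$. The last term is unchanged by $\hL_n$, by \eqref{eq:localize}.
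\end{proof}

\begin{theorem}\label{thm:finite}
At every prime, $X = L_{K(h_r)} \cdots L_{K(h_0)} \Sph$ is $K(t)$-locally dualizable, and every $\pi_i X$ is a finitely generated $\Z_p$-module.
\end{theorem}
\begin{proof}
The complex $\Tot \cS(\Phi E^\bullet)$ is constructible, by Proposition~\ref{prop:E2} and Corollary~\ref{cor:constructible}. Take $W = \Sph/p$ or $W = K_t$. By \eqref{eq:dictionary} and the same corollary, every group on the $E_2$-page of \eqref{eq:descent} is finite. The vanishing line then shows that all the groups $\pi_i(X/p)$ and $(K_t)_i X$ are finite. Since $X$ is $p$-complete, the first statement implies that each $\pi_i X$ is finitely generated. The second says that $K(t)_* X$ has finite rank, which is equivalent to dualizability~\cite[Theorem 8.6]{HS}.
\end{proof}

\begin{theorem}\label{thm:formula}
Let $p$ be any prime and let $1 \le t < n$. In the derived category, the cochain complex $(K_t)_0 E^\bullet$, which computes the $E_2$-page for $(K_t)_* L_{K(n)} \Sph$, has a finite filtration with one graded piece
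\[R\Gamma(J_{\bs,t}, \chi_\bs)[-d(\bs)]\]
for each of the $2^{n-t}$ chains $\bs = (n = s_0 > \cdots > s_l \ge t)$. Here $\chi_\bs$ is the mod $p$ character
\[\prod_{i=1}^l \det(M_i)^{s_{i-1} - s_i} \det(M_{i-1}/M_i)^{-s_i}\]
of $Q_{\bs,t}$. The cohomology of each piece is computed by a spectral sequence
\[H^i\Big( Q_{\bs,t}, \ \chi_\bs \otimes {\textstyle\bigwedge^j} (M_0 \otimes \F_{p^t}^{\,t-1}) \Big) \Longrightarrow H^{i+j}(J_{\bs,t}, \chi_\bs).\]
\end{theorem}
\begin{proof}
By \eqref{eq:dictionary} and Proposition~\ref{prop:E2}, the complex is $x_t^* \hL_n \pi_{n*} \OO$. Apply $x_t^*$ to the filtration of Theorem~\ref{thm:assembly} and use base change. The character has the stated form because $Q_{\bs,t}$ acts on $\delta(G_{i-1})$ by $\det(M_{i-1})$. The last claim is the Hochschild--Serre spectral sequence together with Lemma~\ref{lem:group}(a).
\end{proof}

\subsection{Primes larger than the height}

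For a profinite set $Y = \lim Y_i$ and a spectrum $R$, write $C(Y, R) = \colim R^{Y_i}$. For a profinite group $Q$, the $E_\infty$-ring of \textit{continuous cochains} is
\[(L_{K(t)} \Sph)^{BQ} = \Tot L_{K(t)} C(Q^\bullet, \Sph).\]

\begin{theorem}\label{thm:large}
If $p > n$, there is an equivalence of $E_\infty$-rings
\[(L_{K(t)} \Sph)^{BQ_{\bh,t}} \simeq L_{K(h_r)} \cdots L_{K(h_0)} \Sph.\]
If $\bh'$ refines $\bh$ and has the same endpoints, then the localization map between the right-hand sides corresponds to restriction along $Q_{\bh',t} \subset Q_{\bh,t}$.
\end{theorem}
\begin{proof}
Write $Q = Q_{\bh,t}$. The ring $\pi_0 E^q$ carries a $p$-divisible group $G_0$ of height $n$. After localizing at $K(h_1)$, its pullback has a formal part $G_1$ of height $h_1$ with \'etale quotient. Continuing in this way, we obtain a flag $G_0 \supset \cdots \supset G_r$ over $\pi_0 \Phi E^q$, functorially in $q$. This is the staged deformation of~\cite{MPS}, recorded in terms of $p$-divisible groups. It gives an augmentation $\Spec(\pi_0 \Phi E^\bullet/p) \to \cP_\bh$, and so a map
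\begin{equation}\label{eq:flag}
\pi_{\bh*} \OO \to \Tot \cS(\Phi E^\bullet).
\end{equation}

We show by induction on $r$ that \eqref{eq:flag} is an equivalence. For $r = 0$, this is Corollary~\ref{cor:gaga} together with the proof of Proposition~\ref{prop:E2}. For $r > 0$, Lemma~\ref{lem:group}(b) gives
\[\pi_{\bh*} \OO \simeq R\Gamma(Q, \F_p) \otimes \pi_{t*} \OO,\]
which is a finite sum of shifts of $\pi_{t*} \OO$. By Corollary~\ref{cor:gaga} at height $t$, the source of \eqref{eq:flag} is unchanged by $\hL_t$. So is the target, by \eqref{eq:localize}. It therefore suffices to check \eqref{eq:flag} after tensoring with $\OO_{t,k}$. After that operation neither side changes when we drop $h_r$ from the chain, since over the thickened height $t$ stratum $G_r$ is necessarily the formal part of $G_{r-1}$. The inductive hypothesis now applies.

Next, the trivializations of the flagged Tate module of $G_0/G_r$ form a $Q$-torsor over $\pi_0 \Phi E^\bullet$. \'Etale algebras lift uniquely to $E_\infty$-rings~\cite[Theorem 7.5.0.6]{HA}. Applying this to the finite quotients of $Q$ and taking the colimit, we realize the torsor by a cosimplicial $E_\infty$-algebra $\widetilde E^\bullet$ over $\Phi E^\bullet$. The diagonal of the cobar construction for the $Q$-action sits in a diagram of cosimplicial $E_\infty$-rings
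\[C(Q^\bullet, \Sph) \longrightarrow C(Q^\bullet, \widetilde E^\bullet) \longleftarrow \Phi E^\bullet.\]
All the terms have even $K_t$-homology. On $(K_t)_0$, the right-hand map is a quasi-isomorphism by faithfully flat descent. Under it, the left-hand map becomes the composite
\[R\Gamma(Q, \F_{p^t}) \to R\Gamma(J_{\bh,t}, \F_{p^t}) = x_t^* \pi_{\bh*} \OO \to x_t^* \Tot \cS(\Phi E^\bullet),\]
because the torsor is pulled back from $\cP_\bh$. This composite is an equivalence, by Lemma~\ref{lem:group}(b) and \eqref{eq:flag}. By Lemma~\ref{lem:tot} below, both maps in the diagram become equivalences after applying $\Tot L_{K(t)}$. Since $\Tot \Phi E^\bullet = X$, this is the desired equivalence.

For a refinement $\bh'$, the pullback of the flag for $\bh$ is a subflag of the flag for $\bh'$. So the $Q_{\bh',t}$-torsor is a reduction of the pullback of the $Q_{\bh,t}$-torsor. This gives a map between the two diagrams, which on their left-hand terms is restriction.
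\end{proof}

\begin{lemma}\label{lem:tot}
Let $Z^\bullet$ be a cosimplicial $K(t)$-local spectrum such that the cochain complex $K(t)_* Z^\bullet$ is acyclic. Then $\Tot Z^\bullet = 0$.
\end{lemma}
\begin{proof}
The spectra $W$ such that $\Tot(W \otimes V \otimes Z^\bullet) = 0$ for all $V$ form a thick tensor ideal. It contains $K(t)$, because $K(t) \otimes V$ is a sum of shifts of $K(t)$, so that the Bousfield--Kan spectral sequence vanishes at $E_2$. Let $F$ be a generalized Moore spectrum of type $t$. Then the ideal contains $E_t \otimes F$, which is finitely built from $K_t$. By Hopkins--Ravenel, $L_t \Sph$ lies in the thick tensor ideal generated by $E_t$~\cite[Theorem 4.18]{Mathew}, so the ideal contains $L_t F$. Hence $F \otimes \Tot Z^\bullet = \Tot(L_t F \otimes Z^\bullet) = 0$. Since $\Tot Z^\bullet$ is $K(t)$-local, it vanishes.
\end{proof}

\section{Final remarks}

\begin{remark}
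When $t = n-1$ there are two chains, and Theorem~\ref{thm:formula} is a fiber sequence
\[R\Gamma(J, \F_{p^t}) \longrightarrow (K_t)_0 E^\bullet \longrightarrow R\Gamma(J, {\det}^{1-n})[-n], \qquad J = \Z_p^\times \ltimes T_p H_{n-1}.\]
The shift and the character agree, up to the convention for the action of $\Z_p^\times$, with those of the Heyer--Jacquet module found in~\cite{BMRSSWZ} for completed coefficients. For $p = n = 2$ both outer terms have cohomology $H^*(\Z_2^\times, \F_2) = \F_2[x] \otimes \Lambda(\zeta)$. The six cells found in~\cite{BGH} are what results if the connecting map is multiplication by $x^3$.
\end{remark}

\begin{remark}
The second assertion of Theorem~\ref{thm:finite} does not follow from the first, since there are invertible $K(2)$-local spectra whose homotopy groups are not finitely generated~\cite[Theorem 15.1]{HS}. What gives finiteness here is that the sheaves involved extend from Lubin--Tate space to all of $\cX_n$. By a thick subcategory argument, the theorem holds with any finite spectrum in place of $\Sph$. By chromatic fracture, it also shows that $L_{n-1} L_{K(n)} \Sph/p$ has finite homotopy groups at every prime.
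\end{remark}

\begin{remark}
For $p > n$, Corollary~\ref{cor:gaga} and Proposition~\ref{prop:E2} identify the continuous cohomology of the Morava stabilizer group, with coefficients in $\pi_{2j} E_n/p$, with $H^*(\cX_n, \omega^j)$. This suggests that in this range $L_{K(n)} \Sph$ is the ring of functions on the $p$-complete stack of oriented $p$-divisible groups of height $n$, with no completion at the closed point. We have not proven this spectral statement.
\end{remark}

\begin{remark}
When $p \le n$, we do not determine the differentials in the spectral sequences of Theorem~\ref{thm:formula}, nor do we realize its filtration by spectra. Throughout, we have also left out the vertices of the fracture cube which involve height zero. Theorem~\ref{thm:large} suggests that the maps between those vertices are restrictions to parabolic subgroups of $\GL_n(\Z_p)$, which would account for the nonzero map on $\pi_{-3}$ found in~\cite{OArational}.
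\end{remark}

\end{document}
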